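\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,mathrsfs}
\title{Regularity for Anisotropic Harmonic Maps from Surfaces up to a Free Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{conv}{Convention}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\dx}{\,\mathrm{d}x}

\begin{document}
\maketitle

\begin{abstract}
We prove that on a surface, every weak critical point of a smooth elliptic energy that is quadratic in the gradient is smooth, for any compact target manifold. For positive definite energies this holds up to a free boundary. Neither conformal invariance nor stationarity is assumed. In particular, the result applies to the Oseen--Frank energy with arbitrary positive elastic constants.
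\end{abstract}

\section{Introduction}

Harmonic maps with free boundary data serve as simplified models in elasticity and in the theory of liquid crystals, see for example \cite{GJ,MR}. The simplification is that an anisotropic elastic energy is replaced by the Dirichlet energy. For critical points other than minimisers this step is essential, because their regularity theory relies on finding, in the Euler--Lagrange equation, the product of a gradient and a divergence free vector field. Moser and Roberts \cite{MR} showed that for maps into spheres, this method withstands a domain metric that degenerates or blows up at the free boundary. Anisotropy, in contrast, destroys the product structure itself. Even the first question of the theory, whether weak solutions on a two-dimensional domain are continuous, has then remained open to our knowledge. In this article we answer it, both in the interior and at a free boundary.

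Let $\mathcal{M}$ be a smooth Riemannian surface, possibly with boundary, and let $\mathcal{N}\subset\R^n$ be a smooth compact submanifold without boundary, with nearest point projection $\pi_{\mathcal N}$. We consider energies
\begin{equation}\label{energy}
E(v)=\int_{\mathcal M}F(x,v,\nabla v)\,\mathrm{dvol},\qquad F(x,y,p)=\frac12A(x,y)p\cdot p+b(x,y)\cdot p+W(x,y).
\end{equation}
Here $p$ ranges over the linear maps $T_x\mathcal M\to T_y\mathcal N$, the operator $A(x,y)$ is symmetric, and $A$, $b$, $W$ are smooth in $(x,y)$. We always assume the Legendre--Hadamard condition
\begin{equation}\label{LH}
A(x,y)p\cdot p>0\quad\text{whenever $p$ has rank one.}
\end{equation}
A map $v\in W^{1,2}_{\mathrm{loc}}(\mathcal M;\mathcal N)$ is a \emph{critical point} if the derivative of $E(\pi_{\mathcal N}(v+t\zeta))$, computed on the support of $\zeta$, vanishes at $t=0$ for all $\zeta\in C_0^\infty(\mathrm{int}(\mathcal M);\R^n)$. It has \emph{free boundary data} if this remains true when the support of $\zeta$ meets $\partial\mathcal M$. No condition on inner variations is imposed. In short form, our main result is the following.

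\begin{thm}\label{main}
Every critical point of $E$ is smooth in $\mathrm{int}(\mathcal M)$. If it has free boundary data and $A(x,y)$ is positive definite for $x\in\partial\mathcal M$, then it is smooth up to $\partial\mathcal M$.
\end{thm}

The best known example is the Oseen--Frank energy of a unit vector field $v$ depending on two of the three space variables. Its density is
\begin{equation}\label{OF}
k_1(\operatorname{div}v)^2+k_2(v\cdot\operatorname{curl}v+q)^2+k_3|v\times\operatorname{curl}v|^2+(k_2+k_4)\left(\operatorname{tr}(\nabla v)^2-(\operatorname{div}v)^2\right).
\end{equation}
On a matrix $\tau\otimes\xi$ the last term vanishes, and the quadratic part of the others is at least $\min\{k_1,k_2,k_3\}|\tau|^2|\xi|^2$. Thus \eqref{LH} holds.

\begin{cor}
Let $k_1,k_2,k_3>0$ and $k_4,q\in\R$. Every $\mathbb S^2$-valued critical point of class $W^{1,2}$ of the energy with density \eqref{OF} on an open subset of $\R^2$ is smooth.
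\end{cor}

For minimisers, regularity in two dimensions goes back to Morrey, see \cite{Mo}; minimisers of \eqref{OF} were studied by Hardt, Kinderlehrer and Lin \cite{HKL}. For general critical points of the Dirichlet energy, the interior part of Theorem \ref{main} is due to H\'elein \cite{He1,He2}. Rivi\`ere \cite{Ri2} extended it to all conformally invariant energies of quadratic growth, which settled a conjecture of Hildebrandt. A recent alternative approach to harmonic maps and related systems can be found in \cite{DF}. By a theorem of Gr\"uter \cite{Gr}, a conformally invariant energy is the sum of a Dirichlet energy and the integral of the pull-back of a $2$-form. The principal part of its Euler--Lagrange system is therefore the Laplacian. For the energy \eqref{energy}, the principal part is an arbitrary symmetric strongly elliptic system whose coefficients depend on the solution.

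Outside the conformally invariant class there are counterexamples. Frehse \cite{Fr} found a discontinuous critical point of a two-dimensional integral that is quadratic in the gradient, with coefficients that are irregular in $x$; see also \cite{BF}. A variant of his example, given at the end of this article, has continuous coefficients arbitrarily close to those of the Dirichlet energy. Thus closeness of the coefficients to the isotropic ones is not by itself a reason for regularity.

In dimension three and higher, weakly harmonic maps may be nowhere continuous \cite{Ri1}. For stationary ones there is partial regularity in the interior \cite{Ev,Be2} and at a free boundary \cite{Sc,MR}, and the resulting bound on the dimension of the interior singular set is optimal \cite{JLY}. We do not treat these dimensions, nor Lagrangians whose leading part fails to be a quadratic form.

The proof of Theorem \ref{main} rests on a compensation estimate of a new kind, Theorem \ref{comp}. Its simplest case states that for $c,w\in C_0^\infty(\R^2)$,
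\begin{equation}\label{model}
\left|\int_{\R^2}c\left((\partial_1w)^2-(\partial_2w)^2\right)\mathrm dx\right|\le C\|\nabla w\|_{L^{2,\infty}}\left(\|c\|_{L^\infty}\|\Delta w\|_{L^1}+\|\nabla c\|_{L^2}\|\nabla w\|_{L^2}\right).
\end{equation}
The quadratic form on the left is not a null Lagrangian; it merely has mean zero on the unit circle. For $c=1$ and with $\|\Delta w\|_{L^1}^2$ on the right, inequalities of this type are due to Maz'ya and Shaposhnikova \cite{MS}, and they were generalised by Stolyarov \cite{St}. What matters for us is that a variable coefficient is allowed and that one factor on the right is the weak norm. The proof compares a function with functions of one sign on balls of all sizes, and then counts the interaction of each pair of points only once. This bookkeeping is reminiscent of Glimm's interaction potential \cite{Gl}.

The estimate allows us to replace every quadratic expression in $\nabla v$ by its average over the directions in frequency space. After this averaging the equation has a geometric structure again. If $L(y,\xi)$ is the symbol of the principal part, then in the interior the average of $L(y,\xi)^{-1}$ over $|\xi|=1$ is the inverse of a Riemannian metric on the target. (Up to a factor, this average is one of the tensors of Barnett and Lothe \cite{BL} in anisotropic elasticity.) The nonlinear term turns out to be given by the Levi-Civita connection of this metric. At the boundary the same is true with a different metric. We can then conclude with H\'elein's Coulomb frames and a decay estimate in $L^{2,\infty}$, in the manner of \cite{Be1,He3}.

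The article is arranged as follows. Section \ref{spaces} fixes notation and recalls three known tools. In Section \ref{firstvar} we remove the constraint and derive a model system. The interaction estimate is proved in Section \ref{interaction} and the compensation estimate in Section \ref{compensation}. Section \ref{freezing} treats the linear system and introduces the metric on the target. We derive the decay estimate in Section \ref{decay} and deduce $\varepsilon$-regularity and Theorem \ref{main} in Section \ref{epsreg}.

\begin{conv}
Repeated Latin component indices are summed from $1$ to $n$. The letter $C$ stands for constants that may change from line to line. They depend at most on $n$, on the bounds for the coefficients specified in Section \ref{firstvar}, and on fixed cutoff functions.
\end{conv}

\section{Local Coordinates and Function Spaces}\label{spaces}

As our results are local, we replace $\mathcal M$ by a relatively open set $\mathscr U\subset\R\times[0,\infty)$ and absorb the volume density into $F$. After rescaling we will be in one of two situations, which we treat simultaneously:
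\begin{itemize}
\item the \emph{interior case}, where $\Omega=\Sigma=\R^2$ and $d=2$;
\item the \emph{boundary case}, where $\Omega=\R\times(0,\infty)$, $\Sigma=\R\times\{0\}$ and $d=1$.
\end{itemize}
We identify $\Sigma$ with $\R^d$ and write $B_r=B_r(0)$, $\Omega_r=\Omega\cap B_r$ and $\varrho=\operatorname{dist}(\cdot,\Sigma)$. Thus $\varrho=0$ in the interior case. In the boundary case, functions on $\Omega$ are extended to $\R^2$ by even reflection when necessary.

We denote the norms of $L^q$ and of the Lorentz spaces $L^{2,1}$ and $L^{2,\infty}=(L^{2,1})^*$ by $\|\cdot\|_q$, $\|\cdot\|_{2,1}$ and $\|\cdot\|_{2,\infty}$; see \cite[Chapter 3]{He3} for their properties. We have $\|X\|_{L^q(B_r)}\le C_qr^{2/q-1}\|X\|_{2,\infty}$ for $1\le q<2$. By the Poincar\'e and Sobolev inequalities it follows that
\begin{equation}\label{poincare}
[u]_{BMO}\le C\|\nabla u\|_{2,\infty},\qquad \|u-\bar u\|_{L^q(\Omega_1)}\le C_q\|\nabla u\|_{L^{2,\infty}(\Omega_1)}\quad(q<\infty),
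\end{equation}
where $\bar u$ is the average over $\Omega_1$.

Let $\mathcal G$ be the closure of $\{\nabla\zeta:\zeta\in C_0^\infty(\R^2;\R^n)\}$ in $L^2(\Omega;\R^{n\times2})$. It consists of all gradients in $L^2$. Let $\Pi$ be the orthogonal projection onto $\mathcal G$. In the interior case $\Pi$ is a matrix of second order Riesz transforms. In the boundary case it is obtained by extending the first column of a field evenly and the second oddly, applying the planar projection, and restricting to $\Omega$. In both cases $\Pi$ is bounded on $L^q$ for $1<q<\infty$ and on $L^{2,\infty}$. The commutator theorem of Coifman, Rochberg and Weiss and \eqref{poincare} give the following.

\begin{lem}[\cite{CRW}]\label{crw}
If $c\in L^\infty(\Omega)$ and $\nabla c\in L^{2,\infty}$, then $\|[c,\Pi]X\|_2\le C\|\nabla c\|_{2,\infty}\|X\|_2$.
\end{lem}

We also need the classical div-curl estimate in the following form, compare \cite{Be1}.

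\begin{lem}\label{divcurl}
Let $c,w\in W^{1,2}_{\mathrm{loc}}(\R^2)$ have gradients in $L^2$, with $c$ bounded. Let $Y\in L^2(\R^2;\R^2)$ be divergence free and compactly supported. Then
\[
\left|\int_{\R^2}c\,Y\cdot\nabla w\dx\right|\le C\|\nabla c\|_2\|Y\|_2\|\nabla w\|_{2,\infty}.
\]
\end{lem}

\begin{proof}
By truncation we may assume that $w$ is bounded. The integral then equals $-\int w\,Y\cdot\nabla c\dx$. By \cite{CLMS}, the norm of $Y\cdot\nabla c$ in the Hardy space $\mathcal H^1$ is at most $C\|Y\|_2\|\nabla c\|_2$. Now use the duality of $\mathcal H^1$ and $BMO$ together with \eqref{poincare}.
\end{proof}

\begin{lem}[{\cite[Chapter 4]{He3}, \cite{Sch}}]\label{gauge}
Let $\omega^0\in L^2(\Omega_1;\mathfrak{so}(n)\otimes\R^2)$. There exists $P\in W^{1,2}(\Omega_1;SO(n))$ such that $\omega=(\nabla P+P\omega^0)P^T$ satisfies $\|\omega\|_2+\|\nabla P\|_2\le3\|\omega^0\|_2$ and such that the extension of $\omega$ by zero is divergence free in $\R^2$.
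\end{lem}

\begin{proof}
Minimise $\|\nabla P+P\omega^0\|_2$ by the direct method. Comparison with the identity gives the inequality. The variations $e^{t\zeta Y}P$, with $Y\in\mathfrak{so}(n)$ and $\zeta\in C^\infty(\R^2)$, give $\int_{\Omega_1}\omega\cdot\nabla\zeta\dx=0$.
\end{proof}

Finally we fix a smooth radial function $\varphi$, on $\R$ or on $\R^2$, with $0\le\varphi\le1$, such that $\varphi(\xi)=1$ for $|\xi|\le1$ and $\varphi(\xi)=0$ for $|\xi|\ge2$. We set $\psi(\xi)=\varphi(\xi)-\varphi(2\xi)$.

\section{The First Variation of $E$}\label{firstvar}

The class of energies \eqref{energy} is large enough for the constraint to be absorbed into the Lagrangian. Let $\chi\colon\R^n\to[0,1]$ be smooth, equal to $1$ near $\mathcal N$, and supported in a tubular neighbourhood of $\mathcal N$. For $y\in\R^n$ and $p\in\R^{n\times2}$ define
\[
\tilde F(x,y,p)=\chi(y)\Big(F\big(x,\pi_{\mathcal N}(y),D\pi_{\mathcal N}(y)p\big)+\tfrac12|p-D\pi_{\mathcal N}(y)p|^2\Big)+\tfrac12(1-\chi(y))|p|^2 .
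\]
This Lagrangian has the form \eqref{energy} and satisfies \eqref{LH}. Its quadratic part is positive definite at every $x$ where that of $F$ is. If $v$ takes values in $\mathcal N$, then $D\pi_{\mathcal N}(v)\nabla v=\nabla v$, and therefore
\[
\tilde F(x,v+t\zeta,\nabla v+t\nabla\zeta)=F\big(x,\pi_{\mathcal N}(v+t\zeta),\nabla\pi_{\mathcal N}(v+t\zeta)\big)+O\big(t^2(1+|\nabla v|^2)\big).
\]
From now on we write $F$, $A$, $b$, $W$ for the extended Lagrangian and its coefficients. After shrinking $\mathscr U$, the coefficients and each of their derivatives are bounded on $\mathscr U\times\R^n$, and \eqref{LH} holds uniformly. A critical point satisfies
\begin{equation}\label{EL}
\int_{\mathscr U}\big(F_p(x,v,\nabla v)\cdot\nabla\zeta+F_y(x,v,\nabla v)\cdot\zeta\big)\dx=0
\end{equation}
for all $\zeta\in C_0^\infty(\mathscr U;\R^n)$. Whenever $\mathscr U$ meets $\R\times\{0\}$, we assume here that $v$ has free boundary data and that $A$ is uniformly positive definite on $\mathscr U\times\R^n$. By mollification and dominated convergence, \eqref{EL} extends to all $\zeta\in W^{1,2}\cap L^\infty$ with compact support in $\mathscr U$.

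Given $\Lambda\ge1$, let $\mathcal K$ be the compact set of all symmetric linear maps $\sA$ of $\R^{n\times2}$ with $|\sA|\le\Lambda$ and
\begin{equation}\label{coercive}
\int_\Omega\sA V\cdot V\dx\ge\Lambda^{-1}\int_\Omega|V|^2\dx\quad\text{for all }V\in\mathcal G.
\end{equation}
In the interior case, \eqref{coercive} is a uniform Legendre--Hadamard condition by Plancherel's theorem. In the boundary case it implies that condition and follows from uniform positive definiteness.

Our model system involves a map $A\in C^2(\R^n;\mathcal K)$ with $|DA|+|D^2A|\le\Lambda$ and two error terms $G\in L^2(\Omega_1;\R^{n\times2})$ and $h\in L^1(\Omega_1;\R^n)$. For $u\in W^{1,2}(\Omega_1;\R^n)$ it reads
\begin{equation}\label{system}
\int_{\Omega_1}J\cdot\nabla\zeta\dx=\int_{\Omega_1}s\cdot\zeta\dx,\qquad J=A(u)\nabla u+G,\quad s_i=h_i-\frac12\partial_iA(u)\nabla u\cdot\nabla u,
\end{equation}
for all $\zeta\in W^{1,2}\cap L^\infty(\Omega;\R^n)$ that vanish outside a compact subset of $B_1$. Here $\partial_i=\partial/\partial y^i$.

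If $v$ solves \eqref{EL} and $r\le1$, then $u(x)=v(x_0+rx)$ solves \eqref{system} with $A=A(x_0,\cdot)$, for a fixed $\Lambda$, and
\begin{equation}\label{errors}
|G|\le Cr(1+|\nabla u|),\qquad |h|\le Cr(1+|\nabla u|^2).
\end{equation}
We are in the interior case if $B_r(x_0)\subset\mathscr U$, and in the boundary case if $x_0\in\R\times\{0\}$ and the upper half of $B_r(x_0)$, including its flat boundary, lies in $\mathscr U$.

\section{An Interaction Estimate}\label{interaction}

In this section we work in $\R^d$ with $d\in\{1,2\}$. For a real function $f\in L^1(\R^d)$ and a ball $B$ of radius $\rho$ let
\[
[f]_B=\sup\left\{\int f\zeta\,\mathrm dy:\ \zeta\in C_0^1(B),\ \rho\|\nabla\zeta\|_\infty\le1\right\},\qquad [f]=\sup_B\,[f]_B .
\]
Let $\mathcal B_k$ be the family of balls with radius $4\cdot2^{-k}$ and centre in $2^{-k}\Z^d$. We first show that, up to errors that are summable over all positions and scales, an integrable function has a sign on each of these balls.

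\begin{lem}\label{sign}
Let $f\in L^1(\R^d)$ and $\mathcal B=\bigcup_{k=k_0}^{k_1}\mathcal B_k$. For every $B\in\mathcal B$ there is a function $f_B\in L^1(\R^d)$ that does not change sign in $B$, such that
\[
[f-f_B]_B\le[f]_B\qquad\text{and}\qquad\sum_{B\in\mathcal B}[f-f_B]_B\le C\|f\|_1,
\]
with $C$ independent of $k_0$ and $k_1$.
\end{lem}

\begin{proof}
We modify $f$ successively, going through the balls of $\mathcal B_{k_1}$ in some order, then through those of $\mathcal B_{k_1-1}$, and so on. Suppose that we have arrived at the ball $B$ with the function $\tilde f$. Let $\mu_\pm=\int_B\tilde f^\pm$. We subtract from $\tilde f$ the function
\[
d_B=\min\{\mu_+,\mu_-\}\left(\frac{\tilde f^+}{\mu_+}-\frac{\tilde f^-}{\mu_-}\right)\mathbf 1_B,
\]
understood as $0$ if one of $\mu_\pm$ vanishes. It has integral zero and is supported in $B$. The subtraction multiplies $\tilde f$ pointwise by a factor in $[0,1]$, lowers its $L^1$-norm by exactly $\|d_B\|_1$, and leaves a function that does not change sign in $B$. Later steps preserve the last property. Hence $\sum_B\|d_B\|_1\le\|f\|_1$, the process converges in $L^1$ within each generation, and
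\[
f_k=f-\sum_{l=k}^{k_1}\sum_{B'\in\mathcal B_l}d_{B'}
\]
does not change sign in any ball of $\mathcal B_k$. Since $d_{B'}$ has integral zero, for $B\in\mathcal B_k$ we have
\[
[f-f_k]_B\le\sum_{l=k}^{k_1}2^{k-l}\sum_{B'\in\mathcal B_l,\ B'\cap B\neq\emptyset}\|d_{B'}\|_1 .
\]
For $l\ge k$, a ball of $\mathcal B_l$ meets a bounded number of balls of $\mathcal B_k$. So the sum of these quantities over $B\in\mathcal B_k$ and over $k$ is at most $C\|f\|_1$. Set $f_B=f_k$ if $[f-f_k]_B\le[f]_B$, and $f_B=0$ otherwise.
\end{proof}

For a bounded kernel $K$ we write $K[f,g]=\iint K(y,z)f(y)g(z)\,\mathrm dy\,\mathrm dz$. In the next lemma the bound $C\|f\|_1\|g\|_1$ would be obvious. The point is to replace one of the factors by a much weaker quantity.

\begin{lem}\label{inter}
For $k\in\Z$ let $K_k\in C^\infty(\R^d\times\R^d)$ be supported in $\{2^{-k-1}\le|y-z|\le2^{1-k}\}$, with $|D^jK_k|\le2^{jk}$ for $j=0,1,2$. If $f,g\in L^1(\R^d)$ and $[f],[g]\le M$, then
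\[
\sum_{k\in\Z}|K_k[f,g]|\le CM(\|f\|_1+\|g\|_1).
\]
\end{lem}

\begin{proof}
It suffices to sum over a finite range $k_0\le k\le k_1$. Let $\mathcal B$, $f_B$ and $g_B$ be as in Lemma \ref{sign}, and define
\[
E_k(y,z)=\varphi(2^{k-1}(y-z))-\varphi(2^{k+2}(y-z)).
\]
This kernel is symmetric and non-negative, and it equals $1$ on the support of $K_k$. Choose a smooth partition of unity $(\chi_B)_{B\in\mathcal B_k}$ of non-negative functions, with $\chi_B$ supported in the ball of radius $2^{-k}$ concentric with $B$ and $|D^j\chi_B|\le C2^{jk}$ for $j\le2$. Let $K_B$ and $E_B$ be the products of $K_k$ and $E_k$ with $\chi_B(\frac{y+z}2)$. They belong to $C_0^\infty(B\times B)$, and $|K_B|\le E_B$.

Let $Q$ be either of these two kernels. Applying the definition of $[\cdot]_B$ in each variable, we see that $|Q[f_1,f_2]|\le C[f_1]_B[f_2]_B$ for all $f_1,f_2\in L^1$. As $[f_B]_B\le2M$, it follows that
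\begin{equation}\label{replace}
|Q[f,g]-Q[f_B,g_B]|\le CM\big([f-f_B]_B+[g-g_B]_B\big).
\end{equation}

Consider first the case $g=f$. Since $E_B[f_B,f_B]\ge0$, inequality \eqref{replace} bounds the negative part of $E_B[f,f]$. Thus
\[
\sum_{B\in\mathcal B}|E_B[f,f]|\le\sum_{k=k_0}^{k_1}E_k[f,f]+CM\|f\|_1.
\]
The sum on the right telescopes to at most six terms of the form
\[
\pm\int f(y)\int\varphi(2^j(y-z))f(z)\,\mathrm dz\,\mathrm dy,
\]
and the inner integral is bounded by $CM$. Hence $\sum_B|E_B[f,f]|\le CM\|f\|_1$. Applying this to $f+g$ and $f-g$ and using the symmetry of $E_B$, we obtain
\begin{equation}\label{polar}
\sum_{B\in\mathcal B}|E_B[f,g]|\le CM(\|f\|_1+\|g\|_1).
\end{equation}
Finally, neither $f_B$ nor $g_B$ changes sign in $B$, so $|K_B[f_B,g_B]|\le|E_B[f_B,g_B]|$. We apply \eqref{replace} on both sides, sum over $B$, and use \eqref{polar} and Lemma \ref{sign}.
\end{proof}

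\begin{cor}\label{schwartz}
Let $\kappa$ be a Schwartz function on $\R^d$ with $\kappa(0)=0$. Let $c_k\in C^\infty(\R^d)$ satisfy $|D^jc_k|\le2^{jk}$ for $j=0,1,2$. If $f,g\in L^1(\R^d)$ and $[f],[g]\le M$, then
\[
\sum_{k\in\Z}\left|\iint c_k(y)\kappa(2^k(y-z))f(y)g(z)\,\mathrm dy\,\mathrm dz\right|\le C_\kappa M(\|f\|_1+\|g\|_1),
\]
where $C_\kappa$ is bounded by a fixed Schwartz seminorm of $\kappa$.
\end{cor}

\begin{proof}
Since $\kappa(0)=0$, the $k$-th kernel is the sum over $l\in\Z$ of
\[
K_{k,l}(y,z)=c_k(y)\kappa(2^k(y-z))\psi(2^{k-l}(y-z)).
\]
We have $|D^jK_{k,l}|\le C_\kappa2^{-|l|}2^{j(k-l)}$ for $j\le2$. For $l\le0$ this follows from $\kappa(0)=0$, and for $l>0$ from the decay of $\kappa$. Apply Lemma \ref{inter} for each fixed $l$, with $k-l$ in place of $k$, and sum over $l$.
\end{proof}

\section{Compensation Estimate With Integrable Sources}\label{compensation}

We say that $X\in L^2(\Omega;\R^2)$ \emph{has the source} $f\in L^1(\Sigma)$ if
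\begin{equation}\label{source}
\int_\Omega X\cdot\nabla\zeta\dx=\int_\Sigma f\zeta\,\mathrm dy
\end{equation}
for all $\zeta\in C_0^\infty(\R^2)$, and hence for all Schwartz functions $\zeta$. For matrix valued fields this is understood row by row.

We use the unitary Fourier transform on $\Sigma$. Let $S_k$ be the multiplier on $\Sigma$ with symbol $\varphi(2^{-k}\xi)$, and set $\Delta_k=S_k-S_{k-1}$ and $\tilde\Delta_k=S_{k+2}-S_{k-3}$. The symbol of $\tilde\Delta_k$ equals $1$ for $2^{k-2}\le|\xi|\le2^{k+2}$.

\begin{lem}\label{sourcebounds}
If $X$ has the source $f$, then
\[
\int|\hat f|^2|\xi|^{-d}\,\mathrm d\xi\le C\|X\|_2^2,\qquad [f]\le C\|X\|_{2,\infty},\qquad\|\tilde\Delta_kf\|_4\le C2^{3kd/4}\|X\|_{2,\infty}.
\]
\end{lem}

\begin{proof}
For the first inequality, test \eqref{source} with functions on $\Sigma$ whose Fourier transform lies in $C_0^\infty(\R^d\setminus\{0\})$, extended harmonically in the boundary case. For the second, test with a function supported in a ball of radius $\rho$, multiplied by $\varphi(x_2/\rho)$ in the boundary case.

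For the third, let $g\in C_0^\infty(\Sigma)$ and take $\zeta=\tilde\Delta_kg$, multiplied by $\varphi(2^kx_2)$ in the boundary case. Bernstein's inequality gives $\|\nabla\zeta\|_{L^q(\Omega)}\le C2^{k(1+3d/4-2/q)}\|g\|_{4/3}$ for $q\ge\frac43$. Hence
\[
\|\nabla\zeta\|_{2,1}\le C\|\nabla\zeta\|_{4/3}^{1/2}\|\nabla\zeta\|_4^{1/2}\le C2^{3kd/4}\|g\|_{4/3},
\]
and the claim follows by duality.
\end{proof}

We call an operator $T$, taking real functions on $\Sigma$ to real functions on $\Omega$, \emph{admissible} if
\[
\widehat{Tf}(\xi)=|\xi|^{-1}a(\xi/|\xi|)\hat f(\xi)\qquad\text{or}\qquad\widehat{Tf}(\xi,x_2)=a(\xi/|\xi|,x_2|\xi|)\hat f(\xi)
\]
in the interior or the boundary case, respectively. The symbol $a$ is a smooth function on $\mathbb S^1$ in the first case, and $a(\pm1,\cdot)$ are Schwartz functions on $[0,\infty)$ in the second. If $T'$ is admissible with symbol $a'$, then by Plancherel's theorem
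\begin{equation}\label{plancherel}
\int_\Omega Tf\,T'g\dx=\int m(\xi/|\xi|)\hat f(\xi)\overline{\hat g(\xi)}\,|\xi|^{-d}\,\mathrm d\xi,
\end{equation}
where $m=a\overline{a'}$ or $m=\int_0^\infty a(\cdot,t)\overline{a'(\cdot,t)}\,\mathrm dt$, respectively. We write $\langle T,T'\rangle$ for the mean value of $m$ on $\mathbb S^{d-1}$.

Fix a real radial function $\sigma$ on $\Sigma$ with $\hat\sigma\in C_0^\infty(\R^d\setminus\{0\})$ and $\int|\hat\sigma|^2|\xi|^{-d}\,\mathrm d\xi=1$. Then
\begin{equation}\label{residue}
\langle T,T'\rangle=\int_\Omega T\sigma\,T'\sigma\dx .
\end{equation}
Let $T_0$ be the admissible operator with symbol $1$ in the interior case and $\sqrt2e^{-t}$ in the boundary case. For the pair $(T_0,T_0)$ we have $m=1$.

\begin{thm}\label{comp}
Let $T$ and $T'$ be admissible. Suppose that $X$ and $Y$ have the sources $f$ and $g$, and that $\|X\|_{2,\infty},\|Y\|_{2,\infty}\le M$. Then for every $c\in L^\infty(\Omega)$ with $\nabla c\in L^2$,
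\begin{multline*}
\left|\int_\Omega c\,\big(Tf\,T'g-\langle T,T'\rangle\,T_0f\,T_0g\big)\dx\right|\\
\le C_{T,T'}M\Big(\|c\|_\infty(\|f\|_1+\|g\|_1)+\|\nabla c\|_2(\|X\|_2+\|Y\|_2)\Big).
\end{multline*}
The constant $C_{T,T'}$ is bounded by the product of fixed seminorms of the two symbols.
\end{thm}

\begin{rem}
Inequality \eqref{model} follows if we take $X=Y=\nabla w$ and $T=T'=\partial_\alpha(-\Delta)^{-1}$, and subtract the results for $\alpha=1$ and $\alpha=2$.
\end{rem}

\begin{proof}
By homogeneity we may assume that sufficiently many seminorms of the symbols are bounded by $1$. Set $\epsilon_k=2^{-kd/2}\|\tilde\Delta_kf\|_2$. By Lemma \ref{sourcebounds} we have $\sum_k\epsilon_k^2\le C\|X\|_2^2$.

There is a rapidly decreasing function $\alpha$ on $\overline\Omega$ such that
\[
T\Delta_kf(x)=\int_\Sigma2^k\alpha(2^k(x-y))f(y)\,\mathrm dy .
\]
Consider the measure $\mathrm d\mu_k=2^k|\alpha(2^k(x-y))|\dx\,\mathrm dy$ on $\Omega\times\Sigma$. Its marginals are bounded by $C2^{k(1-d)}\mathrm dx$ and $C2^{-k}\mathrm dy$. Since $T\Delta_kf=T\Delta_k\tilde\Delta_kf$, Schur's test and Lemma \ref{sourcebounds} give $\|T\Delta_kf\|_4\le C2^{k/2}M$. Summing, and arguing likewise for $g$, we find that
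\begin{equation}\label{L4}
\|TS_kf\|_4+\|T'S_kg\|_4\le C2^{k/2}M.
\end{equation}
By \eqref{plancherel}, the functions $TS_kf$ converge in $L^2(\Omega)$ to $Tf$ as $k\to\infty$ and to $0$ as $k\to-\infty$. Therefore
\begin{equation}\label{telescope}
\int_\Omega c\,Tf\,T'g\dx=\sum_{k\in\Z}\int_\Omega c\,\big(T\Delta_kf\;T'S_kg+TS_{k-1}f\;T'\Delta_kg\big)\dx .
\end{equation}

We first move the coefficient $c$ onto the sources. Regard $c$ as a function on $\R^2$, and let $c_k$ be its image under the planar multiplier $\varphi(2^{3-k}\xi)$. Then $|D^jc_k|\le C2^{jk}\|c\|_\infty$ for $j\le2$. Define
\[
\gamma_k=2^{k/2}\|c-c_k\|_{L^4(\R^2)}+2^{-k/2}\|\nabla c_k\|_{L^4(\R^2)} .
\]
By Bernstein's inequality, $\gamma_k\le C\sum_j2^{-|j-k|/2}\|\nabla(c_j-c_{j-1})\|_2$, so $\sum_k\gamma_k^2\le C\|\nabla c\|_2^2$. We claim that
\begin{equation}\label{cosc}
\int|c(x)-c_k(y)|^4\,\mathrm d\mu_k\le C2^{-k(1+d)}\gamma_k^4 .
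\end{equation}
For $c(x)-c_k(x)$ this follows from the bound on the first marginal. For $c_k(x)-c_k(y)$ we substitute $x=y+z$ and use that
\[
\int_\Sigma|c_k(y+z)-c_k(y)|^4\,\mathrm dy\le|z|^4\sup_{z'\in\R^2}\|\nabla c_k\|^4_{L^4(\Sigma+z')}\le C|z|^42^{k(2-d)}\|\nabla c_k\|_{L^4(\R^2)}^4 .
\]
In the boundary case the last step is Bernstein's inequality in the variable $x_2$. As $\int_\Omega2^k|\alpha(2^kz)||z|^4\,\mathrm dz\le C2^{-5k}$, we obtain \eqref{cosc}.

The restriction of $c_k$ to $\Sigma$ has its spectrum in $\{|\xi|\le2^{k-2}\}$, so $\Delta_k(c_kf)=\Delta_k(c_k\tilde\Delta_kf)$. H\"older's inequality with respect to $\mu_k$, together with \eqref{L4} and \eqref{cosc}, now gives
\begin{align*}
&\left|\int_\Omega\big(c\,T\Delta_kf-T\Delta_k(c_kf)\big)T'S_kg\dx\right|\le\int|c(x)-c_k(y)|\,|\tilde\Delta_kf(y)|\,|T'S_kg(x)|\,\mathrm d\mu_k\\
&\qquad\le C\left(2^{-k(1+d)/4}\gamma_k\right)\left(2^{k(d-1)/2}\epsilon_k\right)\left(2^{k(1-d)/4}2^{k/2}M\right)=CM\gamma_k\epsilon_k .
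\end{align*}
The sum over $k$ is at most $CM\|\nabla c\|_2\|X\|_2$. In the second half of \eqref{telescope} we replace $c\,T'\Delta_kg$ by $T'\Delta_k(c_kg)$ in the same way.

We carry out these steps for the pair $(T_0,T_0)$ as well, multiply by $\langle T,T'\rangle$, and subtract. By \eqref{plancherel}, what remains of the integral in the statement is
\[
\sum_{k\in\Z}\iint\Big(c_k(y)\kappa_1(2^k(y-z))+c_k(z)\kappa_2(2^k(y-z))\Big)f(y)g(z)\,\mathrm dy\,\mathrm dz,
\]
where
\[
\kappa_j(y)=(2\pi)^{-d}\int\big(m(\xi/|\xi|)-\langle T,T'\rangle\big)\psi(\xi)\varphi(j\xi)|\xi|^{-d}e^{-i\xi\cdot y}\,\mathrm d\xi,\qquad j=1,2.
\]
These are Schwartz functions. They vanish at $0$, because $\psi$ and $\varphi$ are radial and $\langle T,T'\rangle$ is the mean value of $m$. Since $[f],[g]\le CM$ by Lemma \ref{sourcebounds}, Corollary \ref{schwartz} completes the proof.
\end{proof}

\section{The Linear System and a Metric on the Target}\label{freezing}

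Here we express a gradient $V$ through the field $\mathsf aV$, for variable coefficients $\mathsf a$, by means of constant coefficient operators. The method of freezing the coefficients at the point of evaluation and estimating the error by commutators is that of Chiarenza, Frasca and Longo \cite{CFL}.

Let $\mathcal K'$ be a bounded open neighbourhood of $\mathcal K$ in the space of symmetric maps, on which \eqref{coercive} holds with $2\Lambda$ in place of $\Lambda$. For $\sA\in\mathcal K'$ define
\[
L_\sA=\Pi\sA\Pi+I-\Pi,\qquad\Pi_\sA=L_\sA^{-1}\Pi .
\]
Then $\Pi_\sA$ is self-adjoint, and $V=\Pi_\sA X$ is the unique element of $\mathcal G$ such that $\sA V-X$ is orthogonal to $\mathcal G$.

If $X$ has the source $f\in L^1(\Sigma;\R^n)$, then
\begin{equation}\label{TA}
\Pi_\sA X=T_\sA f
\end{equation}
for a matrix $T_\sA$ of admissible operators whose symbols depend smoothly on $\sA$. In the interior case we have $\widehat{T_\sA f}=(L(\xi)^{-1}\hat f)\otimes i\xi$, where $L(\xi)\tau=(\sA(\tau\otimes\xi))\xi$ is positive definite for $\xi\neq0$.

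In the boundary case, \eqref{coercive} and Plancherel's theorem show that the forms
\[
\mathfrak a_\pm(U,U_1)=\int_0^\infty\sA(\pm iU,U')\cdot\overline{(\pm iU_1,U_1')}\,\mathrm dt
\]
are coercive on $W^{1,2}((0,\infty);\mathbb C^n)$. Hence there are unique matrix valued functions $U_\pm$ with $\mathfrak a_\pm(U_\pm\tau,U_1)=\tau\cdot\overline{U_1(0)}$ for all $\tau\in\mathbb C^n$ and all $U_1$, and they depend smoothly on $\sA$. Then \eqref{TA} holds with the symbol $(\pm iU_\pm,U_\pm')$. The functions $U_\pm$ solve ordinary differential systems with constant coefficients. By the Legendre--Hadamard condition, the leading coefficient is invertible and no characteristic root is purely imaginary. Thus $(U_\pm,U'_\pm)$ takes values in the stable subspace. It decays exponentially together with all its derivatives in $t$ and $\sA$, locally uniformly in $\sA$.

\begin{lem}\label{parametrix}
There exist an exponent $p>2$ and a countable family of smooth functions $t_\nu$ of $\sA$, operators $\Pi_\nu$, and matrices $T_\nu$ of admissible operators with the following properties.
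\begin{enumerate}
\item We have $\Pi_\sA=\sum_\nu t_\nu(\sA)\Pi_\nu$ and $T_\sA=\sum_\nu t_\nu(\sA)T_\nu$ for $\sA\in\mathcal K$. If $X$ has the source $f$, then $\Pi_\nu X=T_\nu f$. For every seminorm $|\cdot|$ on the symbols, $\sum_\nu\|t_\nu\|_{C^1}|T_\nu|<\infty$.
\item Let $\mathsf a\colon\Omega\to\mathcal K$ with $\nabla\mathsf a\in L^{2,\infty}$, and define $\mathcal PX=\sum_\nu t_\nu(\mathsf a)\Pi_\nu X$. Then $\mathcal P=\mathcal P\Pi$, the norms of $\mathcal P$ on $L^2$, $L^p$ and $L^{2,\infty}$ are at most $C$, and
\begin{equation}\label{param}
\|V-\mathcal P(\mathsf aV)\|_2\le C\|\nabla\mathsf a\|_{2,\infty}\|V\|_2\quad\text{for all }V\in\mathcal G.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The operators $L_\sA$ are self-adjoint, uniformly positive and uniformly bounded on $L^2$. So for a small $t>0$ the norm of $I-tL_\sA$ on $L^2$ is uniformly less than $1$. They are also uniformly bounded on $L^{4/3}$ and $L^4$. By the Riesz--Thorin theorem there is $p>2$ such that the norm of $I-tL_\sA$ is uniformly less than $1$ on $L^q$ for $\frac p{p-1}\le q\le p$. Hence $\sA\mapsto\Pi_\sA$ is a smooth map into the bounded operators on these spaces.

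Each derivative of this map is a finite sum of products of $L_\sA^{-1}$, $\Pi$ and constant matrices. By Lemma \ref{crw} and the identity $[c,L_\sA^{-1}]=-L_\sA^{-1}[c,L_\sA]L_\sA^{-1}$, its commutator with a bounded function $c$ has norm at most a constant times $\|\nabla c\|_{2,\infty}$ on $L^2$.

Multiply $\Pi_\sA$ and $T_\sA$ by a function in $C_0^\infty(\mathcal K')$ that equals $1$ on $\mathcal K$. Expand the products in real Fourier series in the variable $\sA$ on a cube containing $\mathcal K'$. Let $t_\nu$ be the trigonometric functions and $\Pi_\nu$, $T_\nu$ the coefficients. The norms of $\Pi_\nu$ on the above spaces $L^q$, the constants in their commutator estimates, and the seminorms of $T_\nu$ decay faster than any power of the frequency. This proves everything except \eqref{param}; the bound on $L^{2,\infty}$ follows by interpolation.

Write $\sA=\sum_\beta\sA_\beta E^\beta$ in a basis of the symmetric maps. For $V\in\mathcal G$ and each $\sA\in\mathcal K$ we have $V=\Pi_\sA(\sA V)$, that is,
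\[
V(x)=\sum_{\nu,\beta}t_\nu(\sA)\sA_\beta\,(\Pi_\nu E^\beta V)(x)
\]
almost everywhere. Since $\sum_{\nu,\beta}|\Pi_\nu E^\beta V|$ is finite almost everywhere, the right-hand side is continuous in $\sA$, and the exceptional null set may be chosen independent of $\sA$. We may therefore insert $\sA=\mathsf a(x)$. This gives
\[
V-\mathcal P(\mathsf aV)=\sum_{\nu,\beta}t_\nu(\mathsf a)[\mathsf a_\beta,\Pi_\nu]E^\beta V,
\]
and \eqref{param} follows.
\end{proof}

Let $T_*$ be the operator \eqref{TA} for $n=1$ and $\sA=I$. Thus $\Theta=T_*\sigma$ is the gradient field with source $\sigma$. Let $\Theta^l\in\mathcal G$ have $\Theta$ as its $l$-th row and zero in the other rows. We define
\begin{equation}\label{defH}
V^l(\sA)=\Pi_\sA\Theta^l,\qquad H^{lm}(\sA)=\int_\Omega V^l(\sA)\cdot\Theta^m\dx .
\end{equation}
In mechanical terms, $H^{lm}$ is the mean displacement in direction $m$ produced by the load $\sigma$ in direction $l$.

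\begin{lem}\label{metric}
The matrix $H(\sA)$ is symmetric, positive definite and smooth in $\sA\in\mathcal K'$. Its derivative in the direction $\mathsf B$ is
\begin{equation}\label{dH}
DH^{lm}(\sA)\mathsf B=-\int_\Omega\mathsf BV^l(\sA)\cdot V^m(\sA)\dx .
\end{equation}
\end{lem}

\begin{proof}
The restriction of $\Pi_\sA$ to $\mathcal G$ is the inverse of the positive self-adjoint operator $\Pi\sA\Pi$ on $\mathcal G$. Its derivative is therefore $-\Pi_\sA\mathsf B\Pi_\sA$. It remains to note that $\Theta^1,\dots,\Theta^n$ are linearly independent elements of $\mathcal G$.
\end{proof}

Given the coefficients $A\colon\R^n\to\mathcal K$ of \eqref{system}, we write $H(y)=H(A(y))$ and regard $H^{-1}$ as a Riemannian metric on $\R^n$. Its Christoffel symbols $\Gamma^m_{ij}=\Gamma^m_{ji}$ satisfy
\begin{equation}\label{compatible}
\partial_iH^{lm}+\Gamma^l_{ij}H^{jm}+\Gamma^m_{ij}H^{jl}=0.
\end{equation}
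As $\mathcal K$ is compact, the functions $H^{\pm1}$, $H^{\pm1/2}$ and $\Gamma^m_{ij}$ are bounded by $C$ together with their first derivatives.

\section{The Averaged Equation and a Decay Estimate}\label{decay}

Throughout this section $u$ is a solution of \eqref{system}. With all norms taken on $\Omega_1$, we set
\[
M=\|\nabla u\|_{2,\infty}+\|\varrho\nabla u\|_\infty,\qquad\delta=\|G\|_2+\|h\|_1+\|\varrho h\|_2,\qquad\varepsilon=\|\nabla u\|_2+M+\delta,
\]
and we assume that $\varepsilon\le1$. Errors will be measured by $\mathcal E=\varepsilon M+\delta$. Note that $\varepsilon(M+\delta)\le\mathcal E\le M+\delta$.

Choose $\eta_0\in C_0^\infty(B_1)$ with $\eta_0=1$ on $B_{3/4}$, and let $\mathsf a=A(\bar u+\eta_0(u-\bar u))$ on $\Omega$. Then $\mathsf a=A(u)$ in $\Omega_{3/4}$, and $\|\nabla\mathsf a\|_{2,\infty}\le CM$ by \eqref{poincare}. Let $\mathcal P$ be the corresponding operator from Lemma \ref{parametrix}. For any fixed $\eta\in C_0^\infty(B_{3/4})$ we have
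\[
\mathsf a\nabla(\eta(u-\bar u))=\eta J-\eta G+\mathsf a((u-\bar u)\otimes\nabla\eta).
\]
Hence \eqref{param} and \eqref{poincare} give
\begin{equation}\label{represent}
\nabla(\eta(u-\bar u))=\mathcal P(\eta J)+R_1+R_2,\qquad\|R_1\|_2\le C\mathcal E,\quad\|R_2\|_2+\|R_2\|_p\le CM .
\end{equation}

We now fix $\eta$ with $\eta=1$ on $B_{1/2}$, and define $w=(w_1,\dots,w_n)$, up to a constant, by
\[
\nabla w=\Pi(\eta J).
\]
Then $\|\nabla w\|_2\le C\varepsilon$ and $\|\nabla w\|_{2,\infty}\le C(M+\delta)$. Let $\mathcal T$ be the space of functions in $W^{1,2}\cap L^\infty(\Omega)$ that vanish outside $\Omega_{1/2}$, with the norm $\|c\|_{\mathcal T}=\|c\|_\infty+\|\nabla c\|_2$. By \eqref{system},
\begin{equation}\label{eqw}
\int_\Omega\nabla w_i\cdot\nabla c\dx=\int_\Omega s_ic\dx\quad\text{for all }c\in\mathcal T.
\end{equation}

For $R,R'\in L^1(\Omega_{1/2})$ we write $R\sim R'$ if
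\[
\left|\int_{\Omega_{1/2}}c\,(R-R')\dx\right|\le C\mathcal E\|c\|_{\mathcal T}\quad\text{for all }c\in\mathcal T.
\]
This holds if $\|R-R'\|_1\le C\mathcal E$. The relation is preserved under multiplication by functions that are bounded by $C$ in $W^{1,2}\cap L^\infty(\Omega_1)$, and in particular by bounded Lipschitz functions of $u$.

\begin{lem}\label{averaged}
We have $s_i\sim-\Gamma^m_{ij}(u)\,\nabla u^j\cdot\nabla w_m$ for $i=1,\dots,n$.
\end{lem}

\begin{proof}
We first construct a field $X$ with a source $f\in L^1(\Sigma;\R^n)$ such that
\begin{equation}\label{Xf}
\|X-\eta J\|_2+\|X\|_{2,\infty}\le C(M+\delta),\qquad\|X\|_2+\|f\|_1\le C\varepsilon .
\end{equation}
Let $\tilde f=\eta s-J\nabla\eta$. Then $\|\tilde f\|_1\le C\varepsilon$, and \eqref{system} gives $\int_\Omega\eta J\cdot\nabla\zeta\dx=\int_\Omega\tilde f\cdot\zeta\dx$ for all smooth $\zeta$. In the interior case we take $X=\eta J$ and $f=\tilde f$. In the boundary case let
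\[
Z(x_1,x_2)=\int_{x_2}^\infty\tilde f(x_1,t)\,\mathrm dt,\qquad X=\eta J-(0,Z),\qquad f=Z(\cdot,0).
\]
An integration by parts in $x_2$ shows that $X$ has the source $f$. By Hardy's inequality and the bound $\varrho|\nabla u|\le M$, we have $\|Z\|_2\le2\|\varrho\tilde f\|_2\le C(M+\delta)$. This proves \eqref{Xf}.

By \eqref{represent}, \eqref{Xf} and Lemma \ref{parametrix}, in $\Omega_{1/2}$ we have
\[
\nabla u=\sum_\nu t_\nu(A(u))T_\nu f+R,\qquad\nabla w_m=T_*f_m+R_m',\qquad\|R\|_2+\|R_m'\|_2\le C(M+\delta).
\]
All terms here have $L^2$-norm at most $C\varepsilon$. In a product of two of these expressions, the terms involving $R$ or $R'_m$ thus have $L^1$-norm at most $C\mathcal E$.

To each of the remaining terms we apply Theorem \ref{comp}, with the factors $t_\nu(A(u))$ absorbed into the test function $c$. By \eqref{Xf} and the summability in Lemma \ref{parametrix}, the total error is at most $C\varepsilon(M+\delta)\|c\|_{\mathcal T}$. The resulting coefficients can be summed with \eqref{residue}, because $\sum_\nu t_\nu(\sA)T_\nu$ maps the source of $\Theta^l$ to $V^l(\sA)$. With the symmetric matrix $q_{lm}=T_0f_l\,T_0f_m$ we obtain
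\begin{align}
\nabla u\otimes\nabla u&\sim\left(\int_\Omega V^l(\sA)\otimes V^m(\sA)\dx\right)\bigg|_{\sA=A(u)}q_{lm},\label{uu}\\
\nabla u\otimes\nabla w_m&\sim\left(\int_\Omega V^l(\sA)\otimes\Theta\dx\right)\bigg|_{\sA=A(u)}q_{lm}.\label{uw}
\end{align}
We contract \eqref{uu} with $\partial_iA(u)$ and use \eqref{dH} and $h\sim0$. In \eqref{uw} we take the trace over the domain indices and use \eqref{defH}. This yields
\[
s_i\sim\frac12\partial_iH^{lm}(u)\,q_{lm},\qquad\nabla u^j\cdot\nabla w_m\sim H^{jl}(u)\,q_{lm}.
\]
By \eqref{compatible} and the symmetry of $q$, we have $\frac12\partial_iH^{lm}q_{lm}=-\Gamma^m_{ij}H^{jl}q_{lm}$. The lemma follows.
\end{proof}

Together with \eqref{eqw}, the lemma says that the covariant divergence of $\nabla w$ along $u$ is negligible. We can now use a moving frame.

\begin{lem}\label{decaylemma}
For $0<\theta\le\frac18$,
\[
\|\nabla u\|_{L^{2,\infty}(\Omega_\theta)}\le C\big(\theta^{1-2/p}+\varepsilon\big)M+C\delta,
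\]
where $C$ and $p>2$ depend only on $n$ and $\Lambda$.
\end{lem}

\begin{proof}
The rows of $H(u)^{1/2}$ form an orthonormal frame for the metric $H^{-1}$ along $u$. As the connection is metric, their connection matrix $\omega^0$ is antisymmetric, and $|\omega^0|\le C|\nabla u|$. Let $P$ and $\omega$ be given by Lemma \ref{gauge}, and let $e_1,\dots,e_n$ be the rows of $PH(u)^{1/2}$. The matrix $(e_a^i)$ and its inverse are bounded by $C$, and
\[
\nabla e_a^m+\Gamma^m_{ij}(u)e_a^i\nabla u^j=\omega_{ab}e_b^m,\qquad\|\nabla e_a\|_2+\|\omega\|_2\le C\varepsilon .
\]
Set $Y_a=e_a^i\nabla w_i$. For $c\in\mathcal T$ we test \eqref{eqw} with $ce_a^i$ and sum over $i$. This gives
\[
\int_\Omega Y_a\cdot\nabla c\dx=\int_\Omega c\,(e_a^is_i-\nabla e_a^m\cdot\nabla w_m)\dx.
\]
By Lemma \ref{averaged} we have $e_a^is_i-\nabla e_a^m\cdot\nabla w_m\sim-e_b^m\,\omega_{ab}\cdot\nabla w_m$, and $\omega_{ab}\cdot\nabla w_m\sim0$ by Lemma \ref{divcurl}. Therefore
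\begin{equation}\label{divY}
\left|\int_\Omega Y_a\cdot\nabla c\dx\right|\le C\mathcal E\|c\|_{\mathcal T}.
\end{equation}
In the boundary case we reflect $e_a$ and $w$ evenly. Then in both cases \eqref{divY} holds on the disc $B=B_{1/2}$ for all $c\in W_0^{1,2}\cap L^\infty(B)$.

Consider the Hodge decomposition $Y_a=\nabla\phi_1+\nabla^\perp\phi_2+Y'$ in $B$, where $\phi_1,\phi_2\in W_0^{1,2}(B)$ and $Y'$ is harmonic. Given $\Xi\in C_0^\infty(B;\R^2)$, let $c\in W_0^{1,2}(B)$ solve $\Delta c=\operatorname{div}\Xi$. By the $L^q$-estimates for the Dirichlet problem, interpolation and the embedding into $L^\infty$ (see \cite[Chapter 3]{He3}),
\[
\|c\|_\infty+\|\nabla c\|_2\le C\|\nabla c\|_{2,1}\le C\|\Xi\|_{2,1}.
\]
Since $\int_B\nabla\phi_1\cdot\Xi\dx=\int_BY_a\cdot\nabla c\dx$, inequality \eqref{divY} implies $\|\nabla\phi_1\|_{2,\infty}\le C\mathcal E$. Next we extend $e_a$ from $B$ to $\R^2$ by inversion and $\phi_2$ by zero. Lemma \ref{divcurl} gives
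\[
\|\nabla\phi_2\|_2^2=\int_Be_a^i\,\nabla^\perp\phi_2\cdot\nabla w_i\dx\le C\mathcal E\|\nabla\phi_2\|_2 .
\]
It follows that $\sup_{B_{1/4}}|Y'|\le C\|Y'\|_{L^1(B)}\le C(M+\delta)$. Inverting $(e_a^i)$, we conclude that in $\Omega_{1/4}$,
\begin{equation}\label{splitw}
\nabla w=W_1+W_2,\qquad\|W_1\|_{2,\infty}\le C\mathcal E,\quad\|W_2\|_\infty\le C(M+\delta).
\end{equation}

It remains to return from $w$ to $u$. Choose $\eta_1\in C_0^\infty(B_{1/4})$ with $\eta_1=1$ on $B_{1/8}$. Then
\[
\Pi(\eta_1J)=\eta_1\nabla w-[\eta_1,\Pi](\eta J).
\]
The kernel of $[\eta_1,\Pi]$ is bounded by $C|x-x'|^{-1}$. By the Hardy--Littlewood--Sobolev inequality, the last term has $L^p$-norm at most $C\|\eta J\|_{2p/(p+2)}\le C(M+\delta)$. We apply $\mathcal P=\mathcal P\Pi$ and use \eqref{splitw}, as well as \eqref{represent} with $\eta_1$ in place of $\eta$. This shows that in $\Omega_{1/8}$, the gradient $\nabla u$ is the sum of a field with $L^{2,\infty}$-norm at most $C\mathcal E$ and a field with $L^p$-norm at most $C(M+\delta)$. H\"older's inequality on $\Omega_\theta$ now gives the claim.
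\end{proof}

\section{$\varepsilon$-Regularity and Regularity up to the Boundary}\label{epsreg}

We return to a solution $v\in W^{1,2}(\mathscr U;\R^n)$ of \eqref{EL}, under the assumptions of Section \ref{firstvar}. We write $B_r^+(x)=B_r(x)\cap(\R\times[0,\infty))$ and
\[
\Phi(x,r)=\|\nabla v\|_{L^{2,\infty}(B_r^+(x))} .
\]
This quantity is invariant under rescaling, and $\int_{B_r^+(x)}|\nabla v|\le Cr\Phi(x,r)$.

We use the classical fact that a H\"older continuous solution of \eqref{EL} is smooth, up to the free boundary, with local bounds in terms of its H\"older seminorm, its energy and the coefficients; see \cite[Chapter VI]{Gi} for the method and \cite{ADN,Mo} for the linear estimates. We recall the steps. As $A(x,v(x))$ is continuous, G\r{a}rding's inequality holds on small balls and half-balls. Testing with $\eta^2(v-\bar v)$ gives a Caccioppoli inequality, and Gehring's lemma gives $\nabla v\in L^q_{\mathrm{loc}}$ for some $q>2$. As long as $q<4$, the linear theory improves $q$ to $2q/(4-q)$. After finitely many steps all finite exponents are reached, and the Schauder estimates apply.

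\begin{thm}\label{epsthm}
There exist $\varepsilon_0,\gamma\in(0,1)$ and $C>0$, depending only on $n$ and the bounds for the coefficients, such that the following holds. Suppose that $x_0\in\mathscr U$, $B_r^+(x_0)\subset\mathscr U$ and
\[
r+\|\nabla v\|_{L^2(B_r^+(x_0))}\le\varepsilon_0 .
\]
\begin{enumerate}
\item If $B_r(x_0)\subset\mathscr U$, then $v$ is smooth in $B_{r/4}(x_0)$, and for $0<\rho\le r$,
\begin{equation}\label{intest}
\Phi(x_0,\rho)\le C\left(\frac\rho r\right)^\gamma(\Phi(x_0,r)+r),\qquad r|\nabla v(x_0)|\le C(\Phi(x_0,r)+r).
\end{equation}
\item If $x_0\in\R\times\{0\}$, then $v$ is smooth in $B^+_{r/32}(x_0)$, and
\[
r^\gamma[v]_{C^{0,\gamma}(B^+_{r/32}(x_0))}\le C(\Phi(x_0,r)+r).
\]
\end{enumerate}
\end{thm}

\begin{proof}
For the first statement, let $B_\rho(x)\subset B_r(x_0)$ and apply Lemma \ref{decaylemma} in the interior case to $u=v(x+\rho\,\cdot)$. By \eqref{errors} we have $M=\Phi(x,\rho)$, $\delta\le C\rho$ and $\varepsilon\le C\varepsilon_0$. Choosing first $\theta$ and then $\varepsilon_0$ small, we obtain
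\[
\Phi(x,\theta\rho)\le\tfrac12\Phi(x,\rho)+C\rho .
\]
Iteration gives the first inequality in \eqref{intest}. It also gives the same bound for $\Phi(x,\rho)$ whenever $x\in B_{r/2}(x_0)$ and $\rho\le r/2$. By Morrey's Dirichlet growth theorem, the map $u=v(x_0+r\,\cdot)$ satisfies
\[
[u]_{C^{0,\gamma}(B_{1/4})}\le C(\Phi(x_0,r)+r).
\]
Hence $u$ is smooth in $B_{1/4}$, with $|\nabla u|\le C$ in $B_{1/8}$. In $B_{1/8}$ we may then regard \eqref{EL} as a linear strongly elliptic system for $u-u(0)$ in non-divergence form. Its leading coefficients are Lipschitz, its first order coefficients are bounded, and its right-hand side is bounded by $Cr$. The interior $W^{2,4}$-estimate gives $|\nabla u(0)|\le C(\operatorname{osc}_{B_{1/8}}u+r)$, which is the second inequality in \eqref{intest}.

For the second statement, let $x\in\R\times\{0\}$ with $B^+_{2\rho}(x)\subset B_r^+(x_0)$, and let $u=v(x+\rho\,\cdot)$. Applying \eqref{intest} on the discs $B_{z_2}(z)$ for $z\in B^+_\rho(x)$, we see that
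\[
M=\|\nabla u\|_{L^{2,\infty}(\Omega_1)}+\|\varrho\nabla u\|_{L^\infty(\Omega_1)}\le C(\Phi(x,2\rho)+\rho).
\]
By \eqref{errors} it follows again that $\delta\le C\rho$ and $\varepsilon\le C\varepsilon_0$. Lemma \ref{decaylemma} in the boundary case, with a new choice of $\theta$ and a smaller $\varepsilon_0$, gives $\Phi(x,\theta\rho)\le\frac12\Phi(x,2\rho)+C\rho$. After decreasing $\gamma$ we conclude that
\begin{equation}\label{bdryest}
\Phi(x,\rho)\le C\left(\frac\rho r\right)^\gamma(\Phi(x_0,r)+r)
\end{equation}
for $x\in B_{r/2}(x_0)\cap(\R\times\{0\})$ and $\rho\le r/2$.

Now let $x\in B^+_{r/8}(x_0)$ and $\rho\le r/8$. If $\rho\ge x_2$, then $B^+_\rho(x)\subset B^+_{2\rho}((x_1,0))$, so \eqref{bdryest} still holds. If $\rho<x_2$, we first use \eqref{intest} on $B_{x_2}(x)$ and then the preceding case with radius $x_2$, and we obtain \eqref{bdryest} once more. Morrey's theorem, applied to the even reflection of $v$, gives the H\"older estimate. Smoothness follows.
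\end{proof}

We can now state and prove the local version of Theorem \ref{main}.

\begin{thm}
Let $E$ be as in \eqref{energy} and \eqref{LH}, and let $v\in W^{1,2}_{\mathrm{loc}}(\mathcal M;\mathcal N)$ be a critical point of $E$. Then $v\in C^\infty(\mathrm{int}(\mathcal M);\mathcal N)$. Suppose in addition that $v$ has free boundary data near a point $x_0\in\partial\mathcal M$, and that $A(x_0,y)$ is positive definite for every $y\in\mathcal N$. Then $v$ is smooth in a neighbourhood of $x_0$ in $\mathcal M$.
\end{thm}

\begin{proof}
Choose coordinates around the point in question and extend the Lagrangian as in Section \ref{firstvar}. At a boundary point, the compactness of $\mathcal N$ ensures that the extended quadratic part is uniformly positive definite once $\mathscr U$ is small enough. Since $|\nabla v|^2$ is integrable, the hypothesis of Theorem \ref{epsthm} holds for all sufficiently small $r$.
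\end{proof}

\begin{rem}
The proof of interior H\"older continuity uses neither the boundedness of $v$ nor the full smoothness of the coefficients. Consider $\frac12\int A(x,v)\nabla v\cdot\nabla v\dx$ for maps into $\R^n$. Suppose that \eqref{LH} holds uniformly, that $A$ is bounded in $C^2$ with respect to $y$, and that $A$ and $D_yA$ are H\"older continuous in $x$ with exponent $\alpha$, uniformly in $y$. Then \eqref{errors} holds with $r^\alpha$ in place of $r$, and the same iteration shows that all $W^{1,2}$-solutions of \eqref{EL} are locally H\"older continuous.

Mere continuity in $x$ does not suffice, as the following variant of Frehse's example \cite{Fr} shows. Let $\mathcal N=\mathbb S^1$. On $B_{1/2}$ set $t=\log(1/|x|)$ and $\vartheta_0=t^{1/4}$, and define
\[
a(x,e^{i\vartheta})=\exp\left(-6\vartheta_0(x)^{-1}\sin(\vartheta-\vartheta_0(x))\right),\qquad a(0,\cdot)=1 .
\]
This function is continuous together with all its derivatives in $\vartheta$. The Euler--Lagrange equation of $\int a(x,e^{i\vartheta})|\nabla\vartheta|^2\dx$ is $2\operatorname{div}(a\nabla\vartheta)=\partial_\vartheta a\,|\nabla\vartheta|^2$. For $\vartheta=\vartheta_0$ and $x\neq0$ it reduces to $2\partial_t^2\vartheta_0=-6\vartheta_0^{-1}(\partial_t\vartheta_0)^2$, and both sides equal $-\frac38t^{-7/4}$. As $\nabla\vartheta_0\in L^2$ and a point has capacity zero, $e^{i\vartheta_0}$ is a critical point in $B_{1/2}$. It is discontinuous at the origin.
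\end{rem}

\end{document}
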